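\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\pl}{\mathsf{PL}}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\rays}{\mathcal{R}}

\title[Sphere boundaries and virtual triangulation]{Hyperbolic Groups with Sphere Boundary That Are Not Virtually Triangulable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge 7$ we construct a torsion-free hyperbolic group with boundary $S^{n-1}$, no finite index subgroup of which is the fundamental group of a closed aspherical piecewise linear manifold. For $n\ge 9$ the same holds with ``triangulable'' in place of ``piecewise linear''. The smooth form of Gromov's realization question for sphere boundaries thus has a negative answer even up to commensurability.
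\end{abstract}

\maketitle

\section{Introduction}

A torsion-free hyperbolic group with Gromov boundary $S^{n-1}$, $n\ge 6$, is the fundamental group of a closed aspherical topological $n$-manifold, unique up to homeomorphism \cite{BLW}. This paper contains two results about these manifolds, a construction and an obstruction. Throughout, manifolds are topological unless we say otherwise, and cohomology has coefficients in $\Z/2$.

The construction (Theorem \ref{thm:closing}) closes up a compact aspherical manifold $W$ in such a way that the resulting fundamental group is hyperbolic with sphere boundary. It needs a piecewise linear ($\pl$) structure on $\partial W$, but none on $W$ itself.

The obstruction (Corollary \ref{cor:main}) comes from choosing $W$ so that its Kirby--Siebenmann class is carried by a subgroup that no finite quotient can see. The closed manifold then has no $\pl$ finite cover and, from dimension $9$ on, no finite cover homeomorphic to a simplicial complex.

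\subsection{History}

The fundamental group of a closed negatively curved Riemannian manifold is torsion-free and hyperbolic, and its boundary is a sphere. Gromov \cite[p.~192]{Gromov} raised the converse question of whether every such group comes from a closed aspherical manifold. Bartels, L\"uck and Weinberger \cite{BLW} answered it positively in the topological category for $n\ge6$. They also gave examples, in dimensions divisible by $4$, where the manifold cannot be smoothed \cite[\S5]{BLW}. These are hyperbolizations of $\pl$ manifolds, and so are $\pl$.

Two questions remain, and to our knowledge both have been open for $n\ge 6$. Must the manifold be $\pl$, or at least triangulable? And does it become triangulable, or even smooth, in a finite cover? There is a good reason to ask the second. All obstructions to smoothing lie in cohomology with finite coefficients, so finite covers remove them one after another whenever the group is good in the sense of Serre.

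Without the condition on the boundary, much more is known. Davis and Hausmann \cite{DH} found non-smoothable aspherical manifolds, Davis and Januszkiewicz \cite{DJ} found ones with no $\pl$ structure, and Davis, Fowler and Lafont \cite{DFL} found non-triangulable ones in all dimensions $n\ge6$. The last two constructions hyperbolize polyhedra that have non-simply connected homology spheres among their links. Such links are exactly what is used in \cite{DJ} to produce boundaries that are \emph{not} spheres.

\subsection{Closing up with sphere boundary}

We avoid singular links by placing all of the non-$\pl$ behavior inside a piece of the following kind.

\begin{definition}
A \emph{block} is a compact connected aspherical manifold $W$, together with a $\pl$ structure on $\partial W$, such that $\pi_1W$ is hyperbolic, $\partial W$ is nonempty and connected, and $\pi_1\partial W\to\pi_1W$ is an isomorphism.
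\end{definition}

\begin{theorem}\label{thm:closing}
Let $W$ be a block of dimension $n\ge6$. Let $P$ be a compact connected $\pl$ manifold whose boundary consists of one or more copies of $\partial W$, for instance $P=\partial W\times[0,1]$. Form $M$ from the relative strict hyperbolization of $P$ by attaching a copy of $W$ to each boundary component. Then $M$ is a closed aspherical manifold, $\pi_1M$ is hyperbolic, and $\partial\pi_1M$ is homeomorphic to $S^{n-1}$.
\end{theorem}

Relative strict hyperbolization is recalled in Section \ref{sec:groups}, and the theorem is proved in Section \ref{sec:closing}. Asphericity and hyperbolicity follow the arguments of Davis, Januszkiewicz and Weinberger \cite{DJW} and of Belegradek \cite{Belegradek}. The work lies in identifying the boundary.

We apply the theorem to the following blocks. Here $\ks\in H^4$ denotes the Kirby--Siebenmann class.

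\begin{theorem}\label{thm:blocks}
For each $n\ge7$ there is an $n$-dimensional block $W$ containing a connected codimension zero submanifold $W_0$ such that
\begin{enumerate}
\item $\pi_1W_0$ has trivial image in every finite quotient of $\pi_1W$;
\item $\ks(W_0)\ne0$, and $\Sq^1\ks(W_0)\neq0$ if $n\ge9$.
\end{enumerate}
\end{theorem}

The proof, in Section \ref{sec:blocks}, uses a torsion-free hyperbolic group that is not residually finite. The first such group was found recently by OpenAI \cite{OpenAI}, and we use the two-dimensional example of Sandhu and Thom \cite{ST}. The idea of building a group with few finite quotients into a closed aspherical manifold goes back to Mess \cite{Mess}.

\subsection{Groups with no triangulable model}

The main result follows quickly from these two theorems.

\begin{corollary}\label{cor:main}
For each $n\ge7$ there is a torsion-free hyperbolic group $\Gamma$ with $\partial\Gamma\cong S^{n-1}$ such that no finite index subgroup of $\Gamma$ is the fundamental group of a closed aspherical $\pl$ manifold. For $n\geq 9$, no finite index subgroup is the fundamental group of a closed aspherical manifold homeomorphic to a simplicial complex.
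\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:closing} to the block of Theorem \ref{thm:blocks}, and let $\Gamma=\pi_1M$. This group is torsion-free because $M$ is aspherical. Let $\Gamma'\le\Gamma$ have finite index, and let $M'\to M$ be the corresponding cover. By (1), $\pi_1W_0$ acts trivially on $\Gamma/\Gamma'$, so the inclusion of $W_0$ in $M$ lifts to an embedding in $M'$. By (2), $\ks(M')\ne0$, and $\Sq^1\ks(M')\ne0$ if $n\ge9$. So $M'$ has no $\pl$ structure, and for $n\ge9$ it has no triangulation (Theorem \ref{thm:manolescu}). Finally, the Borel conjecture holds for hyperbolic groups in these dimensions \cite{BL}, so every closed aspherical manifold with fundamental group $\Gamma'$ is homeomorphic to $M'$.
\end{proof}

In particular, $\Gamma$ is not commensurable with the fundamental group of any closed Riemannian manifold of nonpositive curvature. If finite covers are not allowed, we reach every dimension covered by \cite{BLW}, without using \cite{OpenAI,ST}.

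\begin{theorem}\label{thm:six}
For each $m\ge6$ there is a closed aspherical $m$-manifold $B$ such that $\pi_1B$ is hyperbolic, $\partial\pi_1B\cong S^{m-1}$, and $B$ is not homeomorphic to a simplicial complex.
\end{theorem}

\subsection{Structure of paper}

Sections \ref{sec:groups} and \ref{sec:pl} collect what we need about hyperbolic groups and $\pl$ structures. Proposition \ref{prop:recognition} reduces the recognition of a sphere boundary to two statements about maps of disks.

The hyperbolized manifold gives an action on a $\CAT(-1)$ complex $X$ that is a $\pl$ manifold away from a discrete set of vertices. Section \ref{sec:cover} relates geodesic rays in $X$ to the boundary of the group. Section \ref{sec:extension} contains the key Lemma \ref{lem:rays}, which pushes any $2$-complex in $X$ to infinity along geodesics. The moving complex can be kept off the singular vertices, so the topology at infinity of their links never has to be analyzed. Section \ref{sec:closing} deduces Theorem \ref{thm:closing}, and Section \ref{sec:blocks} proves Theorems \ref{thm:six} and \ref{thm:blocks}.

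\subsection{Discussion}

For an $n$-dimensional block the pair $(W,\partial W)$ is $2$-connected, so $H^k(W)=0$ for $k\ge n-2$ by duality. The class $\ks(W)$ can therefore be nonzero only if $n\ge7$, and $\Sq^1\ks(W)$ only if $n\ge8$. We do not settle the virtual $\pl$ question for $n=6$, or the virtual triangulation question for $n=6,7,8$. We expect these restrictions to belong to the method only.

\begin{conjecture}
Both conclusions of Corollary \ref{cor:main} hold for every $n\ge6$.
\end{conjecture}

In dimension $5$, the question of \cite{DFL} whether any closed aspherical manifold fails to be triangulable appears to be still open.

\section{Hyperbolic groups and hyperbolization}\label{sec:groups}

\subsection{Boundaries of aspherical manifolds}

Let $M$ be a closed aspherical $n$-manifold with hyperbolic fundamental group $\Gamma$, and put $Z=\partial\Gamma$. Then $\overline M=\widetilde M\cup Z$ is a compact finite dimensional ANR, and some homotopy starting at the identity pushes $\overline M$ instantly into $\widetilde M$ (\cite{BM}, \cite[Theorem 2.4]{BLW}). Fix a metric $\bar d$ on $\overline M$. The $\bar d$-diameters of the $\Gamma$-translates of any compact subset of $\widetilde M$ tend to zero as the translates approach $Z$.

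A compact metric space is $LC^1$ if, for $k=0,1$, small maps of $S^k$ extend to small maps of $D^{k+1}$. It has the \emph{disjoint disks property} if any two maps of $D^2$ into it can be approximated by maps with disjoint images.

\begin{proposition}\label{prop:recognition}
If $n\ge6$, and $Z$ is $LC^1$ and has the disjoint disks property, then $Z\cong S^{n-1}$.
\end{proposition}

\begin{proof}
By \cite[Theorem 2.8]{Bestvina}, $Z$ is a homology $(n-1)$-manifold over $\Z$. It is therefore homologically locally connected in every degree \cite[\S V.16]{Bredon}. An $LC^1$ compactum with this property is locally $k$-connected for all $k$ \cite{Hurewicz}. Being finite dimensional, $Z$ is an ANR.

We compute the Quinn index as in \cite{BLW}. The space $\overline M\cup_Z Z\times[0,1)$ is a connected ANR homology $n$-manifold \cite[Proposition 2.5 and Lemma 1.5]{BLW}. The index is inherited by open subsets, is multiplicative, and equals $1$ for manifolds \cite{Quinn}. Comparing the open subsets $\widetilde M$ and $Z\times(0,1)$ shows that $Z$ has index $1$. By the theorems of Edwards and Quinn, an ANR homology manifold of dimension at least $5$ with index $1$ and the disjoint disks property is a manifold \cite[Theorem 1.3]{BLW}. A boundary of a hyperbolic group that is a manifold is a sphere \cite[Theorem 4.4]{KB}.
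\end{proof}

\subsection{Relative strict hyperbolization}

Cone off the boundary components of a triangulated manifold, apply Gromov's orientable hyperbolization and then that of Charney and Davis, and delete the cones again. The outcome is as follows.

\begin{theorem}[\cite{DJ,CD,DJW,Belegradek}]\label{thm:hyperbolization}
Let $P$ be a compact connected $\pl$ $n$-manifold with nonempty boundary. There are a compact connected $\pl$ $n$-manifold $R$ and a map $\psi\colon R\to P$ such that
\begin{enumerate}
\item $\psi$ restricts to a $\pl$ homeomorphism $\partial R\to\partial P$, and $w_1(R)=\psi^*w_1(P)$;
\item the polyhedron $H$ obtained from $R$ by coning off each boundary component is a finite piecewise hyperbolic simplicial complex that is locally $\CAT(-1)$.
\end{enumerate}
\end{theorem}

The statement about $w_1$ holds because the hyperbolized cells are orientable and map to the original cells with degree one. We call $R$ the \emph{relative strict hyperbolization} of $P$.

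\subsection{Cell-like maps}

A compactum is \emph{cell-like} if it is nonempty and has the shape of a point. A map is cell-like if it is proper and all its point preimages are cell-like. We use three facts.
\begin{enumerate}
\item[(C1)] A cell-like map between finite dimensional compacta is a shape equivalence \cite{Lacher}.
\item[(C2)] If $c\colon U'\to U$ is a cell-like map between manifolds, then for any metric on $U$ and any $\epsilon>0$ there is a map $g\colon U\to U'$ with $cg$ $\epsilon$-close to the identity \cite{Lacher}.
\item[(C3)] If $L$ is a $\CAT(1)$ piecewise spherical complex that is a $\pl$ sphere, then the complement of any open ball of radius $\pi$ in $L$ is cell-like.
\end{enumerate}
For (C3), the ball is an open cell by \cite[Lemma 3b.1]{DJ}, and the complement of an open cell in a sphere is cellular by the generalized Schoenflies theorem.

\section{Piecewise linear structures}\label{sec:pl}

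\subsection{The Kirby--Siebenmann class}

The class $\ks(N)\in H^4(N)$ is the obstruction to lifting the stable tangent microbundle of $N$ along $B\pl\to B\Top$, whose fiber $\Top/\pl$ is a $K(\Z/2,3)$. It restricts to the corresponding class of $\partial N$ and of any codimension zero submanifold. It pulls back to the corresponding class of the disk bundle of any vector bundle over $N$. The following facts are in \cite{KS}; see also \cite{Rudyak}.
\begin{enumerate}
\item[(K1)] A closed manifold of dimension at least $5$ has a $\pl$ structure if and only if its class $\ks$ vanishes.
\item[(K2)] Let $Y$ be a closed $\pl$ manifold of dimension at least $5$. Each class $x\in H^3(Y)=[Y,\Top/\pl]$ classifies a $\pl$ structure $Y_x$ on the same topological manifold. The normal invariant of the identity $Y_x\to Y$ is the image of $x$ in $[Y,G/\pl]$.
\item[(K3)] Let $W$ and $R$ be compact $\pl$ manifolds with $\partial W=Y$ and $\partial R=Y_x$, and let $N=R\cup W$. Then $\ks(N)$ is the image of $x$ under
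\[ H^3(Y)\xrightarrow{\ \delta\ }H^4(W,Y)\cong H^4(N,R)\longrightarrow H^4(N). \]
\end{enumerate}

Arbitrary triangulations are excluded by the work of Galewski and Stern together with that of Manolescu.

\begin{theorem}[\cite{GS,Manolescu}]\label{thm:manolescu}
A closed manifold $N$ of dimension at least $5$ with $\Sq^1\ks(N)\ne0$ is not homeomorphic to a simplicial complex.
\end{theorem}

\subsection{A bordism between two structures}

Let $Y_0$ be the nonorientable $S^3$-bundle over $S^1$, and let $x_0$ generate $H^3(Y_0)$. It restricts nontrivially to the fiber.

\begin{lemma}\label{lem:bordism}
Let $Y$ be a closed connected $\pl$ manifold of dimension at least $5$, let $p\colon Y\to Y_0$ be a map, and put $x=p^*x_0$. There are a connected $\pl$ cobordism $C$ from $Y_x$ to $Y$ and a map $C\to Y$ that is the identity on both ends and pulls $w_1(Y)$ back to $w_1(C)$.
\end{lemma}

\begin{proof}
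Work in the oriented $\pl$ bordism groups of $Y$ twisted by $w_1(Y)$. Normally bordant maps to $Y$ represent the same class there.

The $3$-skeleton of $Y_0$ is $S^1\vee S^3$, and $\pi_1(G/\pl)=\pi_3(G/\pl)=0$. By (K2), the normal invariant of $Y_x\to Y$ therefore factors as $Y\to Y_0\to S^4\to G/\pl$. The last map is the normal invariant of a normal map $K\to S^4$, where $K$ has signature divisible by $8$. Make $p$ transverse to a point of the top cell, with preimage $F$. Then $Y_x\to Y$ is normally bordant to the result of replacing a neighborhood $F\times D^4$ in $Y$ by $F\times(K\setminus\operatorname{int}D^4)$. Hence
\[ [Y_x]=[Y]+[F]\cdot[K]. \]
The signature identifies the oriented bordism group in dimension $4$ with $\Z$, so $[K]$ is divisible by $2$. Moving the chosen point around an orientation reversing loop of $Y_0$ reverses the normal orientation of $F$, so $[F]=-[F]$. Thus $[Y_x]=[Y]$.

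Neither end of the resulting bordism bounds over $Y$ by itself, since each has degree one mod $2$. So both ends lie in one component, which we take as $C$.
\end{proof}

\section{The branched cover and its rays}\label{sec:cover}

In Sections \ref{sec:cover}--\ref{sec:closing}, let $W$, $P$ and $M$ be as in Theorem \ref{thm:closing}, and let $R$ and $H$ be as in Theorem \ref{thm:hyperbolization}. Put $\Gamma=\pi_1M$. By van Kampen's theorem, $\Gamma=\pi_1R$.

\subsection{The complex $X$}

Remove the cone points from $H$ and take the universal cover. Then add one vertex to each component of the preimage of a punctured cone neighborhood. This gives a simply connected piecewise hyperbolic complex $X$ with finitely many shapes of simplices, on which $\Gamma$ acts. Let $V$ be the set of added vertices, so that $X\setminus V$ is a $\pl$ $n$-manifold.

The link $L_v$ of $v\in V$ covers a $\CAT(1)$ complex. It is therefore locally $\CAT(1)$ and has no closed geodesic shorter than $2\pi$. By the link condition, $X$ is a complete $\CAT(-1)$ space \cite[\S II.5]{BH}. Write $d$ for its metric.

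Fix $r>0$ so small that the open balls $B(v,3r)$, $v\in V$, are disjoint cone neighborhoods. Fix a base point $o$ outside all of them, and put
\[ \widetilde R=\{x: d(x,V)\ge r\},\qquad X_0=\{x:d(x,V)\ge2r\}. \]
We identify $\widetilde R$ with the universal cover of $R$ and give it its length metric. It is a proper geodesic space on which $\Gamma$ acts freely and cocompactly.

Let $\theta_v\colon X\setminus\{v\}\to L_v$ send $x$ to the initial direction of $[v,x]$. Let $\angle_v(p,q)$ be the distance from $\theta_v(p)$ to $\theta_v(q)$ in the length metric of $L_v$, \emph{not} truncated at $\pi$. Comparison with the hyperbolic plane shows that any rectifiable path $\beta$ from $p$ to $q$ that avoids $v$ satisfies
\begin{equation}\label{eq:angle}
\angle_v(p,q)\le\int_\beta\frac{ds}{\sinh d(v,\beta(s))}.
\end{equation}

\begin{lemma}\label{lem:hyperbolic}
The manifold $M$ is aspherical and $\Gamma$ is hyperbolic.
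\end{lemma}

\begin{proof}
The map $\theta_v$ retracts the simply connected space $X\setminus V$ onto a small sphere about $v$. So $L_v$ is simply connected, and it is the universal cover of $\partial W$. Thus $\widetilde M$ is $\widetilde R$ with a copy of $\widetilde W$ attached to each boundary component, while $X$ is $\widetilde R$ with a cone attached to each. Both kinds of pieces are contractible, so the identity of $\widetilde R$ extends to a homology equivalence $\widetilde M\to X$. As $X$ is contractible, so is $\widetilde M$.

The $1$-skeleton of $X$ is a hyperbolic graph. The group $\Gamma$ acts on it with finitely many orbits of edges, trivial edge stabilizers, and vertex stabilizers that are trivial or isomorphic to $\pi_1W$. If an embedded circuit of bounded length passes through $v\in V$, then \eqref{eq:angle}, applied to the rest of the circuit, bounds the angle between its two edges at $v$. Since $L_v$ is locally finite, each edge lies in only finitely many circuits of any given length. So $\Gamma$ is hyperbolic relative to the infinite vertex stabilizers \cite{Bowditch}. These are hyperbolic, and hence so is $\Gamma$ \cite[Corollary 2.41]{Osin}.
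\end{proof}

We may now use $Z=\partial\Gamma$, $\overline M$ and $\bar d$ from Section \ref{sec:groups}. The subspace $\widetilde R\cup Z$ of $\overline M$ is the Gromov compactification of $\widetilde R$.

\subsection{Detours}

Let $\rays$ be the space of geodesic rays in $X$ starting at $o$, with the topology of locally uniform convergence. A ray $\gamma$ meets each ball $B(v,r)$ in at most one interval. Replace each such interval by a \emph{detour}, meaning a shortest path with the same endpoints in the sphere of radius $r$ about $v$. Call the resulting path $\gamma^*$. The length metric of that sphere is $\sinh r$ times the metric of $L_v$.

\begin{lemma}\label{lem:detour}
The paths $\gamma^*$, $\gamma\in\rays$, are uniform quasi-geodesics in $\widetilde R$.
\end{lemma}

\begin{proof}
The letter $C$ denotes constants depending only on $X$ and $r$. Suppose a geodesic segment starts on the sphere about $v$ and stays outside $B(v,r)$. Its distance from $v$ at time $s$ is at least $\max(r,s-r)$. By \eqref{eq:angle},
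\begin{equation}\label{eq:bounded}
\text{its endpoints make an angle at most $C$ at $v$.}
\end{equation}

Take $p,q\in\gamma^*$ and a shortest path $\beta$ between them in $\widetilde R$, of length $\ell$. We must bound the length of $\gamma^*$ between $p$ and $q$ by $C(\ell+1)$. If both points lie on the detour about $v$, that length is $\sinh r\cdot\angle_v(p,q)$, which is at most $\ell$ by \eqref{eq:angle}.

Suppose next that $p$ and $q$ lie on $\gamma$. Then $d(p,q)\le\ell$. Let $V'$ be the set of vertices whose detours lie between $p$ and $q$. These vertices are $6r$-separated and lie within $r$ of $[p,q]$. So there are at most $C(\ell+1)$ of them, and at most $C(t+1)$ in any ball of radius $t$. It follows that $\sum_{v\in V'}1/\sinh d(v,x)\le C$ for every $x\in\widetilde R$. Summing \eqref{eq:angle} gives
\[ \sum_{v\in V'}\angle_v(p,q)\le C\ell. \]
By \eqref{eq:bounded}, the detour about $v$ has length at most $C(\angle_v(p,q)+1)$. This proves the bound in this case.

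Finally, suppose $p$ lies on the detour about $v$, which ends at $p'$, and that $q$ comes later. Then $\angle_v(p',q)\le C$. If $q\in\gamma$, this is \eqref{eq:bounded}. If $q$ is on the detour about $w$, apply \eqref{eq:bounded} up to the start of that detour, and \eqref{eq:angle} to the path of length $2r$ from there through $w$ to $q$. So the part of $\gamma^*$ from $p$ to $p'$ has length at most $\ell+C$. The same argument applies at $q$, and removing these two end pieces reduces us to the previous case.
\end{proof}

\subsection{Endpoints}

Let $e(\gamma)\in Z$ be the endpoint of the quasi-geodesic ray $\gamma^*$.

\begin{lemma}\label{lem:endpoint}
The map $e\colon\rays\to Z$ is continuous and injective. For every $\epsilon>0$ there is $\eta>0$ with the following property: if $x\in X_0$ satisfies $\bar d(x,Z)<\eta$ and $\gamma\in\rays$ passes within $r$ of $x$, then $\bar d(x,e(\gamma))<\epsilon$.
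\end{lemma}

\begin{proof}
The closed $r$-ball about $x\in X_0$ lies in $\widetilde R$, so $\gamma^*$ passes within $r$ of $x$ in $\widetilde R$. By Lemma \ref{lem:detour} and the Morse lemma, $x$ lies at bounded distance from a geodesic of $\widetilde R$ from $o$ to $e(\gamma)$. The Gromov product of $x$ and $e(\gamma)$ thus tends to infinity uniformly as $x$ approaches $Z$. This proves the last assertion.

Every ray contains points of $X_0$ arbitrarily close to $Z$, and all nearby rays pass within $r$ of any one of them. So $e$ is continuous. If $e(\gamma_1)=e(\gamma_2)$, then $\gamma_1^*$ and $\gamma_2^*$ are at finite Hausdorff distance in $\widetilde R$. Then $\gamma_1$ and $\gamma_2$ are asymptotic in $X$, and hence equal.
\end{proof}

\section{Extension of geodesics}\label{sec:extension}

\subsection{The set of extensions}

Geodesics in $X$ branch, so they cannot be extended continuously. The substitute is that the set of choices is cell-like. This is a local form of \cite[Theorem 3b.2]{DJ}, and we include the argument. Recall that local geodesics in $X$ are geodesics, so the extensions of a segment depend only on its germ at its final point.

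\begin{lemma}\label{lem:celllike}
Let $\sigma$ be a nondegenerate geodesic segment in $X$, and let $t>0$. Suppose that the endpoints of all extensions of $\sigma$ by a length in $[0,t]$ form a compact set $E\subset X\setminus V$. Then the set of endpoints of the extensions by exactly $t$ is cell-like.
\end{lemma}

\begin{proof}
We use induction on the largest codimension of an open simplex that meets $E$. Cover $E$ by cone neighborhoods centered at its points. Choose $N$ so that the closed $t/N$-ball about each point of $E$ lies in one of them. Let $F_i$ be the set of endpoints of extensions by $it/N$. Then $F_0$ is a point, and shortening gives maps $F_{i+1}\to F_i$. By (C1), it suffices to show that their fibers are cell-like. Each fiber is the set of endpoints of the extensions by $t/N$ of a geodesic germ, all within a single cone neighborhood.

Suppose the center of that neighborhood lies in an open $j$-simplex, which we call the axis. If $j=n$, extensions are unique. Otherwise the neighborhood is a ball in the hyperbolic cone on a join $S^{j-1}*L'$. That cone is a union of convex $(j+1)$-dimensional hyperbolic half-spaces bounded by the axis, one for each point of $L'$.

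Suppose the germ lies in no such half-space. Then none of its extensions meets the axis, because a segment ending on the axis lies in a half-space. The open simplices they meet have smaller codimension than the axis, so the inductive hypothesis applies.

Suppose the germ lies in a half-space. A geodesic running along the axis, or in the interior of a half-space, extends uniquely, since its direction lies in a round join factor of the link. Branching can thus occur only when the geodesic hits the axis transversally, and this happens at most once. The possible outgoing directions at that point form the complement of an open $\pi$-ball in its link. The fiber is therefore a point or is homeomorphic to that complement, which is cell-like by (C3).
\end{proof}

\subsection{The contraction}

Let $c\colon X\to X$ move each point a distance $r$ along its geodesic toward $o$, stopping if it reaches $o$. By comparison with the Euclidean plane, $c$ is $1$-Lipschitz. Put
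\[ J=\{o\}\cup\bigcup_{v\in V}[c(v),v],\qquad U=X\setminus J,\qquad U'=c^{-1}(U). \]
The set $J$ is closed and contains both $V$ and $c(V)$. So $U$ and $U'$ are open subsets of the manifold $X\setminus V$.

\begin{lemma}\label{lem:contraction}
The map $c\colon U'\to U$ is cell-like.
\end{lemma}

\begin{proof}
Given a compact set $D\subset U$, let $E$ be the set of points $x$ such that $[o,x]$ meets $D$ at a point within $r$ of $x$. It is closed, since geodesics vary continuously with their endpoints. It misses $V$ by the definition of $J$. Only finitely many vertices of $V$ lie within $2r$ of $D$, so $d(E,V)\ge\epsilon$ for some $\epsilon\in(0,r)$.

Each point of $E$ is joined to $D$ by a segment in $E$ of length at most $r$. The set $\{x:d(x,V)\ge\epsilon\}$ covers a compact space, so it is proper in its length metric. Hence $E$ is compact. Since $c^{-1}(D)$ is a closed subset of $E$, the map is proper. Taking $D=\{y\}$ and applying Lemma \ref{lem:celllike} to $[o,y]$ shows that $c^{-1}(y)$ is cell-like.
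\end{proof}

\subsection{Pushing $2$-complexes to infinity}

By a \emph{$2$-complex} we mean a countable, locally finite simplicial complex of dimension at most $2$.

\begin{lemma}\label{lem:position}
Let $\Lambda$ be a closed subset of $X\setminus V$ of Hausdorff dimension at most $3$. Every map from a $2$-complex to $X\setminus V$ can be uniformly approximated by maps to $X\setminus V$ that miss $\Lambda$.
\end{lemma}

\begin{proof}
Subdivide so that each closed star maps into a bi-Lipschitz $\pl$ chart, and treat the closed simplices one at a time. On a given simplex, approximate by a $\pl$ map, translate in the chart by a small vector, and cut the change off inside the star. The vectors for which the simplex still meets $\Lambda$ form a set of Hausdorff dimension at most $2+3<n$, so they can be avoided. Choose each change small enough to preserve the finitely many earlier ones that it affects.
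\end{proof}

\begin{lemma}\label{lem:rays}
Let $K$ be a $2$-complex, let $f\colon K\to X\setminus V$ satisfy $d(o,f)\ge r$, and let $0<\delta<r$.
\begin{enumerate}
\item For each $j\ge0$ there is a map $f_j\colon K\to X\setminus V$ with $d(c^jf_j,f)\le\delta/2$.
\item There is a continuous map $k\mapsto\gamma_k$ from $K$ to $\rays$ such that $\gamma_k$ passes within $\delta$ of $f(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $f_0=f$. Given $f_j$, move it slightly into $U$ by Lemma \ref{lem:position}, and then compose with an approximate right inverse of $c$, provided by Lemma \ref{lem:contraction} and (C2). This gives $f_{j+1}\colon K\to U'$ with
\[ d(cf_{j+1},f_j)<2^{-j-2}\delta. \]
Since $c$ is $1$-Lipschitz, (1) follows.

For the same reason, and because $X$ is complete, the limits $g_j=\lim_{i\to\infty}c^if_{i+j}$ exist and are uniform. They satisfy $cg_{j+1}=g_j$ and $d(g_0,f)\le\delta/2$. In particular $g_0(k)\ne o$. So the points $g_j(k)$ lie on a single ray $\gamma_k$, at distances $d(o,g_0(k))+jr$ from $o$. The ray depends continuously on $k$ because each $g_j$ does.
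\end{proof}

\section{Sphere boundaries from blocks}\label{sec:closing}

We now prove Theorem \ref{thm:closing}. By Lemma \ref{lem:hyperbolic} and Proposition \ref{prop:recognition}, it remains to show that $Z$ is $LC^1$ and has the disjoint disks property. The first step moves disks out of the blocks.

\begin{lemma}\label{lem:move}
There is a compact set $D\subset\widetilde M$ with the following property. For every map $f$ from a $2$-complex $K$ to $\widetilde M$, there is a map $f'\colon K\to X_0$ such that each pair $\{f(k),f'(k)\}$ lies in a translate of $D$.
\end{lemma}

\begin{proof}
Choose a homotopy equivalence from $M$ to a finite simplicial complex $E$, and lift it to an equivariant map $\alpha\colon\widetilde M\to\widetilde E$. The space $X_0$ is a deformation retract of $\widetilde R$, so it is simply connected. Hence there is an equivariant map $\beta$ from the $2$-skeleton of $\widetilde E$ to $X_0$. Take a simplicial approximation to $\alpha f$ on a subdivision of $K$, and let $f'$ be its composition with $\beta$. Equivariance and cocompactness provide $D$.
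\end{proof}

In particular, $\bar d(f(k),f'(k))$ tends to zero uniformly as $f(k)$ approaches $Z$. Note also that points of $X_0$ close enough to $Z$ lie outside the compact ball $\overline B(o,2r)$, so Lemma \ref{lem:rays} applies to them.

\begin{proof}[Proof of Theorem \ref{thm:closing}]
\emph{The space $Z$ is $LC^1$.} Let $g\colon S^k\to Z$ have small image, where $k\in\{0,1\}$. Since $\overline M$ is an ANR that can be pushed instantly off $Z$, the map $g$ extends to a map $f\colon D^{k+1}\to\overline M$ that has small image and sends the open disk $K$ into $\widetilde M$. Replace $f|_K$ by the map $f'$ of Lemma \ref{lem:move}, and apply Lemma \ref{lem:rays}(2) to obtain rays $\gamma_x$, $x\in K$.

By Lemma \ref{lem:endpoint}, the map $x\mapsto e(\gamma_x)$ is continuous, and $\bar d(e(\gamma_x),f(x))$ is bounded by a fixed function of $\bar d(f(x),Z)$ that tends to zero with its argument. So this map has small image and extends continuously by $g$ to the closed disk. It is the required extension of $g$ inside $Z$.

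\emph{The space $Z$ has the disjoint disks property.} Take maps $g_1,g_2\colon D^2\to Z$ and $\epsilon>0$. Push them slightly into $\widetilde M$, and then into $X_0$ by Lemma \ref{lem:move}. By Lemma \ref{lem:endpoint}, we obtain maps $h_1,h_2\colon D^2\to X_0$ with $d(o,h_i)\geq 2r$ such that
\begin{equation}\label{eq:close}
\bar d(e(\gamma),g_i(x))<\epsilon\quad\text{whenever $\gamma$ passes within $r$ of $h_i(x)$.}
\end{equation}

Choose $j$ with $jr>\max d(o,h_1)+2r$. By Lemma \ref{lem:rays}(1) and $\pl$ approximation, there is a Lipschitz map $h_2'\colon D^2\to X\setminus V$ with $d(c^jh_2',h_2)<r/2$. Since $c^jh_2'$ misses $o$, we have $d(o,h_2')>jr$. The cone
\[ \Lambda=\bigcup_{y\in D^2}[o,h_2'(y)] \]
is a Lipschitz image of $D^2\times[0,1]$, by convexity of the metric. So Lemma \ref{lem:position} gives a map $h_1'$ that misses $\Lambda$ and satisfies $d(h_1',h_1)<r/2$. Choose $0<\delta<r/2$ with $2\delta<d(h_1'(D^2),\Lambda)$.

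Apply Lemma \ref{lem:rays}(2) to $h_1'$ and $h_2'$. We get continuous families of rays $\gamma^1_x$ and $\gamma^2_y$, containing points $p_x$ and $q_y$ within $\delta$ of $h_1'(x)$ and $h_2'(y)$ respectively. The point $p_x\in\gamma^1_x$ is within $r$ of $h_1(x)$, and $c^j(q_y)\in\gamma^2_y$ is within $r$ of $h_2(y)$. By \eqref{eq:close}, the maps $x\mapsto e(\gamma_x^1)$ and $y\mapsto e(\gamma_y^2)$ are $\epsilon$-close to $g_1$ and $g_2$.

Suppose their images meet. Since $e$ is injective, $\gamma^1_x=\gamma^2_y$ for some $x$ and $y$. The choice of $j$ gives $d(o,p_x)<d(o,q_y)$, so $p_x\in[o,q_y]$. By convexity this segment lies within $\delta$ of $\Lambda$. Then $h_1'(x)$ lies within $2\delta$ of $\Lambda$, contrary to the choice of $\delta$.
\end{proof}

\section{Blocks with a persistent obstruction}\label{sec:blocks}

\subsection{A non-triangulable closed manifold}

As in \cite{DFL}, we create the Kirby--Siebenmann class by gluing along a homeomorphism that does not respect the $\pl$ structures. We keep track of some extra data for later use.

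\begin{proposition}\label{prop:base}
For each $m\ge6$ there is a closed aspherical $m$-manifold $B$ such that $\pi_1B$ is hyperbolic with boundary $S^{m-1}$ and $\Sq^1\ks(B)\ne0$. Moreover, $B$ carries a vector bundle $\xi$ of rank $3$ such that $w_1(\xi)=w_1(B)$ and $w_3(\xi)$ divides $\ks(B)$.
\end{proposition}

\begin{proof}
Choose a closed orientable hyperbolic $(m-4)$-manifold $A$ with a map $A\to S^1$ that is surjective on $\pi_1$ \cite{Millson}. Let $L$ be the pullback of the M\"obius line bundle, so that $a=w_1(L)\ne0$.

Let $T\to A$ be the $\RP^4$-bundle $\mathbb P(L\oplus\R^4)$, let $\lambda$ be its tautological line bundle, and put $z=w_1(\lambda)$. Then $H^*(T)$ is free over $H^*(A)$ on $1,z,\dots,z^4$, and $w_1(T)=z+a$. The last trivial summand defines a section $A\subset T$ with normal bundle $L\oplus\R^3$. It is the transverse zero set of a section of $\lambda^*\otimes(L\oplus\R^3)$. Its dual class $u$ therefore satisfies
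\[ u=z^3(z+a),\qquad \Sq^1u=au\ne0. \]
The bundle $\xi_T=\lambda^*\otimes(L\oplus\R^2)$ has $w_1(\xi_T)=z+a$ and $z\,w_3(\xi_T)=u$.

Let $N$ be a closed tubular neighborhood of $A$ in $T$, and let $Y=\partial N$. The $S^3$-bundle $Y\to A$ is pulled back from $Y_0\to S^1$, which gives a map $p\colon Y\to Y_0$. The class $x=p^*x_0$ is nonzero on each fiber, so $\delta x\in H^4(N,Y)$ is the Thom class. With the $\pl$ structure $Y_x$ on its boundary, $N$ is a block.

Let $C$ be the cobordism of Lemma \ref{lem:bordism}, and put $P=C\cup_Y(T\setminus\operatorname{int}N)$, so that $\partial P=Y_x$. Let $R$ be the relative strict hyperbolization of $P$, and put $B=R\cup N$. By Theorem \ref{thm:closing}, $B$ is aspherical and $\pi_1B$ is hyperbolic with sphere boundary.

The maps $R\to P\to T\setminus\operatorname{int}N$ and the identity of $N$ combine to give a map $\phi\colon B\to T$ of degree one mod $2$. So $\phi^*$ is injective. The equality $w_1(B)=\phi^*w_1(T)$ holds because it holds on each piece and the pieces are glued along connected manifolds. By (K3), $\ks(B)=\phi^*u$. Hence $\Sq^1\ks(B)\ne0$, and we may take $\xi=\phi^*\xi_T$.
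\end{proof}

Together with Theorem \ref{thm:manolescu}, this proves Theorem \ref{thm:six}.

\subsection{Disk bundles}

The next step turns a closed manifold with $\ks\ne0$ into a block, using an Euler class to cancel $\ks$ on the boundary.

\begin{lemma}\label{lem:disk}
For each $n\ge7$ there is an orientable $n$-dimensional block $W_0$ with $\ks(W_0)\ne0$, and with $\Sq^1\ks(W_0)\ne0$ if $n\ge9$.
\end{lemma}

\begin{proof}
Let $B$ be a closed aspherical manifold with hyperbolic fundamental group. Let $\xi$ be a vector bundle over $B$ of rank $k=n-\dim B\ge3$, such that $w_1(\xi)=w_1(B)$ and $w_k(\xi)$ divides $\ks(B)$. The disk bundle $W_0$ of $\xi$ is orientable and aspherical, and $\ks(W_0)$ is the pullback of $\ks(B)$. Its boundary is connected and has the same fundamental group, as $k\ge3$. The class $w_k(\xi)$ vanishes on the sphere bundle, so $\ks(\partial W_0)=0$. By (K1), $\partial W_0$ has a $\pl$ structure, which makes $W_0$ a block.

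For $n\ge9$, take $B$ and $\xi$ from Proposition \ref{prop:base} with $m=n-3$.

For $n=7,8$ we use a variant of the $4$-manifold of \cite[\S5a]{DJ}. Let $P$ be the connected sum of the $E_8$ plumbing with $\RP^3\times S^1$, and let $R$ and $H$ be as in Theorem \ref{thm:hyperbolization}. The boundary of $R$ is the Poincar\'e sphere. It bounds a contractible manifold $\Delta$ with nonzero relative Kirby--Siebenmann class \cite{FQ}. So $B=R\cup\Delta$ is a closed orientable $4$-manifold with $\ks(B)\ne0$. It is homotopy equivalent to $H$, hence aspherical with hyperbolic fundamental group, and it maps to $\RP^3\times S^1$ with odd degree. Let $y,t\in H^1(B)$ be pulled back from the generators for the two factors. Then $t^2=0$ and $\ks(B)=y^3t$.

For $n=7$, let $\xi$ be the sum of the line bundles with classes $y$, $t$ and $y+t$. It is orientable, and $w_3(\xi)=y^2t$. For $n=8$, let $\xi$ be the pullback of the quaternionic Hopf bundle under a degree one map $B\to S^4$. Then $w_4(\xi)=\ks(B)$.
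\end{proof}

\subsection{Hiding the obstruction from finite quotients}

We need one more input. Residually finite groups are sofic, so the following is contained in the main theorem of \cite{ST}, which builds on \cite{OpenAI}.

\begin{theorem}[\cite{ST}]\label{thm:nonrf}
There is a finite aspherical $2$-complex whose fundamental group $Q$ is torsion-free, hyperbolic, and not residually finite.
\end{theorem}

Collapse a maximal tree to make this complex the presentation complex $K_Q$ of a presentation $\langle s_1,\dots,s_k\mid r_1,\dots,r_l\rangle$. Fix a word $q$ representing a nontrivial element of $Q$ that lies in every finite index subgroup.

\begin{lemma}\label{lem:kill}
Let $W'$ be an orientable block of dimension $n\ge7$, and let $1\ne g\in\pi_1W'$. Then $W'$ is a codimension zero submanifold of an orientable block $W''$ such that $\pi_1W'\to\pi_1W''$ is injective and $g$ has trivial image in every finite quotient of $\pi_1W''$.
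\end{lemma}

\begin{proof}
Let $\mu$ generate the maximal cyclic subgroup containing $g$. Since $\pi_1W'$ is torsion-free and hyperbolic, $\langle\mu\rangle$ is malnormal. Cyclic subgroups of hyperbolic groups are quasiconvex. An amalgam of two hyperbolic groups over a subgroup that is quasiconvex in both and malnormal in one is hyperbolic \cite{BF,KM}. So
\[ G=\pi_1W'*_{\mu=q}Q \]
is hyperbolic. Every finite quotient of $G$ kills $q$, and hence $\mu$ and $g$.

Attach $k$ orientable $1$-handles to $W'$, labeled $s_1,\dots,s_k$. The new boundary is orientable and has fundamental group $\pi_1W'*\langle s_1,\dots,s_k\rangle$. So we can attach $2$-handles along disjoint embedded circles representing $r_1,\dots,r_l$ and $\mu q^{-1}$. Use $\pl$ attaching maps throughout, and call the result $W''$. It is orientable, and its boundary is a connected $\pl$ manifold with the same fundamental group $G$.

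Up to homotopy, $W''$ is obtained from $W'\sqcup K_Q$ by joining the loops $\mu$ and $q$ with an annulus. This is a graph of aspherical spaces with $\pi_1$-injective edge maps, so it is aspherical. Thus $W''$ is a block.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blocks}]
Take $W_0$ from Lemma \ref{lem:disk}, and choose nontrivial generators $g_1,\dots,g_s$ of $\pi_1W_0$. Apply Lemma \ref{lem:kill} to each in turn to get blocks $W_0\subset W_1\subset\dots\subset W_s=W$. A homomorphism from $\pi_1W$ to a finite group restricts to each $\pi_1W_i$, and so it kills each $g_i$.
\end{proof}

\end{document}
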